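# Quantization of the Hall conductance for continuum electrons with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spin-polarized electrons on a two-dimensional torus, with kinetic energy $(-i\nabla-A)^2/2$, a smooth external potential and the Coulomb repulsion $1/|x|$. There is no lattice, cutoff, screening or Landau-level projection. We prove that a spectral gap above a unique ground state forces the Hall conductance to be an integer, up to an error that vanishes in the thermodynamic limit. For $q$ ground states with the same density, it is a multiple of $1/q$. The gap is assumed at one boundary condition only, and no average over fluxes is taken. We also prove quantization and Galilei covariance of continuum Thouless pumps with interactions of arbitrary range.

## 1. Introduction

Thouless [1] showed that a gapped pump of independent fermions transports an integer charge per cycle. Esslinger, Graf and Santi [2] showed that this theory is Galilei covariant. The Hall effect is the pump driven by a magnetic flux. The basic question behind both is whether quantization holds for the actual many-electron Schrödinger operator.

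### Previous results

- Niu, Thouless and Wu [3] and Avron and Seiler [4] treat interacting continuum particles. Their topological argument assumes a gap for *all* fluxes through the torus and quantizes the *flux average* of the response.
- Hastings and Michalakis [5] removed both restrictions for *lattice* systems with bounded, short-range interactions. Bachmann, Bols, De Roeck and Fraas [6] gave an index theorem covering pumps and fractional conductance. For infinite volume see Kapustin and Sopenko [7] and Drouot [8], and for weak interactions see Giuliani, Mastropietro and Porta [9]. All of these concern lattices with rapidly decaying interactions.
- Bachmann, Schraven, Shapiro and Warzel [10] compute a Hall index for the explicit Laughlin wave function on a thin cylinder.

The proofs in [5–8] rest on Lieb–Robinson bounds. In the continuum these are known for ultraviolet-regularized interactions [11] and, by Lemm, Lu and Singh [12], for smooth finite-range interactions in one dimension. The Coulomb potential is singular and is not integrable at infinity, so it lies outside all these results.

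### The main theorem

Let $\mathbb T=\mathbb R^2/L\mathbb Z^2$. Let $p=-i\nabla-A$ be the covariant momentum on a Hermitian line bundle over $\mathbb T$, with magnetic field $B$. On antisymmetric $N$-particle wave functions define, as a form sum,

$$H=\sum_{i=1}^N\Big(\tfrac12p_i^2+V(x_i)\Big)+\sum_{i<j}w(x_i-x_j),\qquad w(x)=\frac1{L^2}\sum_{0\ne k\in\frac{2\pi}L\mathbb Z^2}\frac{2\pi}{|k|}e^{ikx}.$$

Thus $w$ is the periodic version of $1/|x|$ with a neutralizing background. Any positive coupling constant can be scaled to $1$.

Let $E_1\le E_2\le\dots$ be the eigenvalues, with eigenvectors $\psi_n$, and let $P$ project onto the first $q$ of them. We assume:

- **(A)** $2\le N\le\rho L^2$, and $\|\nabla^jB\|_\infty+\|\nabla^jV\|_\infty\le M_j$ for all $j\ge0$.
- **(G)** $E_{q+1}-E_q\ge g>0$ and $E_q-E_1\le M$.
- **(I)** The particle densities of any two unit vectors in $\operatorname{Ran}P$, each of total mass $N$, differ by at most $M$ in $L^1(\mathbb T)$.

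The potential $V$ may be disordered. Condition (I) is empty for $q=1$. For $q>1$ it is a weak form of the usual local indistinguishability of ground states.

Let $H(\phi)$ and $P(\phi)$ be obtained by replacing $p$ with $p-\phi/L$, for small $\phi\in\mathbb R^2$. As in [4, 5], the Hall conductance $\sigma$, in units of $e^2/h$, is defined by Kubo's formula:

$$\sigma=\frac{2\pi}q\,\Omega,\qquad \Omega=i\operatorname{tr}P[\partial_1P,\partial_2P]\big|_{\phi=0}=-2\operatorname{Im}\sum_{m\le q<n}\frac{\langle\psi_m,J_1\psi_n\rangle\langle\psi_n,J_2\psi_m\rangle}{(E_n-E_m)^2},$$

where $J_\mu=L^{-1}\sum_ip_{i,\mu}$.

**Theorem 1.** *Under (A), (G) and (I),*
$$\operatorname{dist}(q\sigma,\mathbb Z)\le CL^{-1/124},$$
*where $C$ depends only on $\rho,q,g,M$ and the $M_j$.*

To my knowledge this is the first such theorem for interacting particles in the continuum, and the first for Coulomb interactions. As in [5–8], the gap is a hypothesis and is not proved here. The exponent is not optimized.

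### Pumps

Consider $N$ bosons or fermions with one-particle space $L^2(\mathbb R/L\mathbb Z;\mathfrak h)$, where $\mathfrak h$ carries spin, channels or transverse coordinates. With $p=-i\,d/dx$, let

$$H(s,\phi)=\sum_i\Big(\tfrac12(p_i-\phi/L)^2+V(x_i,s)\Big)+W(x_1,\dots,x_N).$$

Here $V$ is bounded, smooth and $T$-periodic in $s$. The interaction $W$ is any permutation-symmetric, possibly operator-valued function that is bounded below and makes the form sum densely defined. The adiabatically pumped charge is

$$\mathcal Q=\frac1q\int_0^T\Omega(s,0)\,ds,\qquad\Omega(s,\phi)=i\operatorname{tr}P[\partial_\phi P,\partial_sP].$$

**Theorem 2.** *Suppose $H(s,0)$ satisfies (G) for all $s$. There are $C,c>0$, depending only on $q,g,M$ and $\int_0^T\|\partial_sV\|_\infty ds$, such that the following holds when $L/\sqrt N\ge C$. The gap stays open for all $\phi$, and the Chern number $\mathcal C\in\mathbb Z$ of $P$ satisfies*
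$$|q\mathcal Q-\mathcal C|\le CNe^{-cL/\sqrt N}.$$
*Suppose also that $W$ is translation invariant, $V$ has spatial period $\ell$, and $v\,nT=m\ell$ with integers $n\geq1$ and $m$. Then the pump $V(x+vs,s)$, of period $nT$, has Chern number*
$$\hat{\mathcal C}=n\,\mathcal C-m\,qN\ell/L.$$

The last formula is the interacting version of the main theorem of [2]. For related lattice results see [6, 13].

### Plan of the proof

We do not prove a Lieb–Robinson bound for $H$ itself. Sections 2–4 replace $H$ by a gapped Hamiltonian $H_*$ with a smooth interaction of range $L^{0.85}$ and almost the same $\Omega$. Both replacements involved have a sign, so no stability theorem for the gap is needed.

Section 5 constructs a bounded Hamiltonian with propagation speed $o(L)$ that agrees with $H_*$ on the vectors occurring in perturbation theory. It need not be gapped, but it suffices to build local generators of flux insertion (Section 6). Section 7 concludes with a determinant argument modelled on [6], in which an energy identity replaces exponential clustering. Section 8 proves Theorem 2.

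## 2. Conventions and consequences of a gap

We may assume that $L$ is large. Constants $C,c$, and those implicit in $\lesssim$, do not depend on $L$. We write $X\simeq Y$ if $\|X-Y\|\le C_nL^{-n}$ for every $n$. Such estimates are uniform in auxiliary positions, scales and times, so polynomially many of them may be added. We fix

$$a=L^{-0.9},\quad \ell_0=L^{-0.175},\quad b=L^{0.8},\quad R=L^{0.85},\quad r=L^{0.95},\quad\Lambda=L^{0.91},\quad\lambda=L^{0.001}.$$

Write $d\Gamma(h)=\sum_ih_i$ and $Q(f)=\sum_if(x_i)$. We use three standard one-particle facts. They are uniform in $L$, as one sees by choosing a local gauge on unit discs.

- Elliptic regularity gives $\|p_{\mu_1}\cdots p_{\mu_n}f\|\le C_n\|(1+p^2)^{n/2}f\|$.
- If $k\geq1$ and $f\in\operatorname{Ran}1(|p|\le k)$, Sobolev's inequality at scale $1/k$ gives
$$|f(x)|+k^{-1}|pf(x)|\le Ck\|f\|.\tag{1}$$
- The wave propagator $\cos(s|p|)$ enlarges supports by at most $|s|$.

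Let $\hat H=\frac12\sum p_i^2+\mathcal U$, where $\mathcal U$ is a real symmetric function on $\mathbb T^N$, bounded apart from possible Coulomb singularities. Call $\hat H$ *gapped* if it satisfies (G) with constants independent of $L$. Denote its eigenvalues by $\hat E_n$ and its rank-$q$ ground projection by $\hat P$. Put $\hat{\mathcal N}=\hat H-\hat E_1+1$.

**Lemma 1.** *Let $\hat H$ be gapped, and let $F,G$ be real symmetric Lipschitz functions on $\mathbb T^N$ with $|\nabla G|\le1$.*

*(a) For $|\phi|\le c$, $\hat H(\phi)$ is gapped, and the first two derivatives of $\hat P(\phi)$ are bounded by $C$.*

*(b) $\|(1-\hat P)F\hat P\|^2\le C\operatorname{tr}(\hat P|\nabla F|^2)$.*

*(c) For sufficiently small $c_0>0$, $\|\hat{\mathcal N}^{1/2}e^{c_0G}Xe^{-c_0G}\|\le C$ for $X=\hat P$ and for $X=(1-\hat P)(\hat H-\hat E_m)^{-1}$, $m\le q$.*

*(d) If $D\ge0$ and $\hat PD\hat P\le\delta\le c$, then $\hat H+D$ is gapped, and its ground projection is within $C\sqrt\delta$ of $\hat P$.*

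*Proof.* Put $j_G=\frac12\sum_i(\nabla_iG\cdot p_i+p_i\cdot\nabla_iG)$. As in [14], gauge transformations give
$$e^{\mp iG}\hat He^{\pm iG}=\hat H\pm j_G+\tfrac12|\nabla G|^2\ge\hat E_1.\tag{2}$$
Hence $\pm j_G\le\hat{\mathcal N}$. The same identity for the circle-valued function $2\pi\sum_ix_{i,\mu}/L$, whose gradient is bounded, gives $\pm J_\mu\le C\hat{\mathcal N}$.

On a contour of bounded length around $\hat E_1,\dots,\hat E_q$, at distance at least $c$ from the spectrum, we have $\|\hat{\mathcal N}^{1/2}(\hat H-\zeta)^{-1}\hat{\mathcal N}^{1/2}\|\le C$. The perturbations
$$\hat H(\phi)-\hat H=-\phi\cdot J+\frac{N|\phi|^2}{2L^2},\qquad e^{c_0G}\hat He^{-c_0G}-\hat H=ic_0j_G-\tfrac12c_0^2|\nabla G|^2$$
are small as forms relative to $\hat{\mathcal N}$. Both operators $X$ are contour integrals of the resolvent, so Neumann series prove (a) and (c). Part (c) is a Combes–Thomas estimate [15].

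Part (b) follows from the sum rule
$$\operatorname{tr}(\hat P|\nabla F|^2)=2\sum_{m\le q<n}(\hat E_n-\hat E_m)|F_{nm}|^2.$$

For (d), min–max shows that no eigenvalue decreases and that the first $q$ increase by at most $\delta$. Moreover, every finite-rank $0\le\Gamma\le1$ satisfies
$$\operatorname{tr}\Gamma(\hat H-\hat E_q)\ge\operatorname{tr}\hat P(\hat H-\hat E_q)+c\operatorname{tr}\Gamma(1-\hat P).\tag{3}$$
Take $\Gamma$ to be the new ground projection, and use $\operatorname{tr}\Gamma\hat H\le\operatorname{tr}\hat P(\hat H+D)\le\operatorname{tr}\hat P\hat H+q\delta$. ∎

Call a closed symmetric set $\mathcal S\subset\mathbb T^N$ *typical* if $\|1_{\mathcal S^c}P\|\le1/4$, where $P$ is the ground projection of the original $H$. Let $G_{\mathcal S}$ be the Euclidean distance to $\mathcal S$.

Suppose $\hat H$ is gapped and $\|\hat P-P\|\le1/4$. Then $\hat P1_{\mathcal S}\hat P\ge\frac34\hat P$, so $\hat P=\hat P1_{\mathcal S}Y$ with $\|Y\|\le4/3$. Lemma 1(c) gives
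$$\|\hat{\mathcal N}^{1/2}e^{c_0G_{\mathcal S}}\hat P\|\le C.\tag{4}$$
This is a form of the principle that a gap implies concentration of measure [16]. Fix one $c_0$ that works for all the Hamiltonians below.

A vector $v$ is *concentrated* if $\|e^{c_0G_{\mathcal S}}v\|\le L^C$ for every typical $\mathcal S$. A condition on the configuration *holds in $v$* if the restriction of $v$ to the set where it fails is $\simeq0$. In a concentrated vector, $G_{\mathcal S}\le\lambda$ holds for each typical $\mathcal S$.

## 3. Estimates for the Coulomb system

We decompose $w$ by scales, following Fefferman and de la Llave [17]. Take a radial, nonincreasing $0\le\chi\in C_c^\infty(\{|x|<1/2\})$. Put $u=\chi*\chi$, normalized so that $\int_0^\infty u(x/\ell)\ell^{-2}d\ell=1/|x|$. Let $u_\ell$ be the periodization of $u(\cdot/\ell)$, and define

$$w_{s,t}=\int_s^tu_\ell\,\frac{d\ell}{\ell^2},\qquad w_{>t}(x)=\frac1{L^2}\sum_{k\ne0}e^{ikx}\int_t^\infty\hat u(\ell k)\,d\ell,\qquad w_s=w-w_{0,s}.$$

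Then $w_{s,t}\ge0$ has range $t$, and $w_{>t}$ has nonnegative Fourier coefficients. For $0\le s\le t\le L$ we have
$$w_s=w_{s,t}+w_{>t}-\hat u(0)t/L^2,\qquad|\nabla^jw_{>t}|\le C_jt^{-1-j},\tag{5}$$
$$|\nabla^jw_s(x)|\le\frac{C_j}{(|x|+s)^{1+j}},\qquad w_s(x)\ge\frac c{|x|+s}-\frac CL,\qquad w_{0,a}(x)\le\frac{1(|x|\le a)}{|x|}.\tag{6}$$

Let $H_s$ be $H$ with $w$ replaced by $w_s$. For a configuration of $n\le N$ particles put
$$S=1+\frac1L\Big(\sum_{i,j}w_{>1}(x_i-x_j)\Big)^{1/2}.$$

**Lemma 2.** *Let $s\in\{0,a\}$, and let $E^{(n)}$ be the ground energy of $H_s(\phi)$ with $n\le N$ particles. Uniformly in $\phi$, and without assuming a gap:*

*(a) $|\nabla S|\le C$, and the total potential energy is at least $cL^2S^2-CL^2$.*

*(b) Both $\sum_jw_s(z-x_j)$, for any $z$, and $U_i:=V(x_i)+\sum_{j\ne i}w_s(x_i-x_j)$ are at least $-CL^{2/3}S$.*

*(c) $|E^{(n)}|\le CL^2$ and $E^{(N)}-E^{(N-1)}\le CL^{2/3}$.*

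*Proof.* (a) Write $L(S-1)=\|\sum_je(x_j)\|_{\ell^2}$ with $e(x)=(L^{-1}\hat w_{>1}(k)^{1/2}e^{ikx})_k$. Since $\|\nabla e\|\le C$, we get $|\nabla S|\le C\sqrt N/L$. The energy bound follows from (5) with $t=1$.

(b) Use (5) with $t=L^{2/3}$. The constant term contributes $O(L^{2/3})$. Cauchy–Schwarz in Fourier space gives
$$\Big|\sum_jw_{>t}(z-x_j)\Big|\le w_{>t}(0)^{1/2}LS\lesssim L^{2/3}S.$$
Omitting one term of this sum changes it by $O(1/t)$.

(c) The lower bound on $E^{(n)}$ follows from (a). For the upper bound, tile $\mathbb T$ by $\lceil\sqrt\rho L\rceil^2$ equal squares. In each, place a normalized orbital of bounded kinetic energy, the moduli being translates of one another. The total density has no Fourier modes with $0<|k|<c$, so the full Slater determinant has interaction energy at most $CL^2$. Now occupy a uniformly random set of $n$ orbitals. The mean interaction energy is multiplied by a factor in $[0,1]$, which gives $E^{(n)}\le CL^2$.

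For the last bound, let $\Phi$ be an $(N-1)$-particle ground state. By (a), $\langle\Phi,S^2\Phi\rangle\le C$. Fix a small constant $\epsilon$. Let $f_z$ be a normalized orbital of bounded kinetic energy in the disc $|x-z|\le\epsilon$, with $|f_z|=f(\cdot-z)$. Let $F_z=\prod_j\theta(x_j-z)$, where $0\le\theta\le1$ is smooth, vanishes for $|x|\le\epsilon$ and equals $1$ for $|x|\ge2\epsilon$. Create a particle in $f_z$ on top of $F_z\Phi$ and call the result $\Psi_z$.

Since the supports are disjoint, there are no exchange terms. Hence $\|\Psi_z\|=\|F_z\Phi\|$ and
$$\langle\Psi_z,(H_s-E^{(N-1)})\Psi_z\rangle\le\tfrac12\big\||\nabla F_z|\Phi\big\|^2+C+\langle\Phi,\varphi_+(z)\Phi\rangle,$$
where $\varphi(z)=\sum_j\int|f_z(x)|^2w_s(x-x_j)\,dx$.

Average over $z\in\mathbb T$. The average of $\|\Psi_z\|^2$ is at least $1-4\pi\epsilon^2\rho\ge\frac12$, and that of the gradient term is at most $C$. The function $\varphi$ has nonpositive mean and is at least $-CL^{2/3}S$ by (b). So its positive part $\varphi_+$ has mean at most $CL^{2/3}S$. The variational principle finishes the proof. ∎

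The next lemma quantifies the exchange hole. Let $\mathfrak a(x)$ be the annihilation field, and let $\gamma_2(e)=\int\|\mathfrak a(x)\mathfrak a(x+e)v\|^2dx$. Thus $\langle v,\sum_{i\ne j}F(x_i-x_j)v\rangle=\int F\gamma_2$.

**Lemma 3.** *Let $v$ be antisymmetric with $\|v\|\le1$, and put $\mathcal T=\sum_i\|(1+p_i^2)v\|^2$. For almost every $e$,*
$$\gamma_2(e)\lesssim\sqrt{N\mathcal T},\qquad\text{and}\qquad\gamma_2(e)\lesssim|e|^2\log(2/|e|)\,\mathcal T\quad\text{if }|e|\le1.$$

*Proof.* For $k=1,2,4,\dots$ let $\mathfrak b_k$ be the part of $\mathfrak a$ with $|p|\le k$. Put $\mathfrak b_{1/2}=0$, $\mathfrak a_k=\mathfrak b_k-\mathfrak b_{k/2}$ and $N_k=\int\|\mathfrak a_k(x)v\|^2dx$. Then $N_k\le N$ and $\sum_kk^4N_k\lesssim\mathcal T$.

The anticommutation relations and (1) give $\|\mathfrak b_k(x)\|\lesssim k$ and $\|\nabla\mathfrak b_k(x)\|\lesssim k^2$, where $\nabla$ is the covariant derivative. Telescope $\mathfrak a(x)\mathfrak a(y)=\sum_kY_k(x,y)$, with
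$$Y_k(x,y)=\mathfrak b_k(x)\mathfrak b_k(y)-\mathfrak b_{k/2}(x)\mathfrak b_{k/2}(y)=-\mathfrak b_k(y)\mathfrak a_k(x)+\mathfrak b_{k/2}(x)\mathfrak a_k(y).$$

For each $e$, the $L^2(dx)$ norms of $Y_k(x,x+e)v$ and $(\nabla_yY_k)(x,x+e)v$ are $O(k\sqrt{N_k})$ and $O(k^2\sqrt{N_k})$ respectively. Also $Y_k(x,x)=0$. Integrating along the segment from $x$ to $x+e$ gives
$$\gamma_2(e)^{1/2}\lesssim\sum_k\min(k^{-1},|e|)\,k^2\sqrt{N_k}.$$
The second bound follows by Cauchy–Schwarz. The first follows from $N_k\lesssim\min(N,k^{-4}\mathcal T)$. ∎

Let $m(x)$ be the density of the state $P/q$, and put $n_{z,\ell}=Q(\chi((\cdot-z)/\ell))$. Set $m_{z,\ell}=q^{-1}\operatorname{tr}(Pn_{z,\ell})$ for $\ell\ge\ell_0$, and $m_{z,\ell}=0$ for $\ell<\ell_0$.

**Lemma 4.** *In a concentrated vector, $|n_{z,\ell}-m_{z,\ell}|\le L^{0.36}$ holds, uniformly in $z$ and $0<\ell\le R$. So does the condition that every unit disc contains at most $L^{3/4}$ particles.*

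*Proof.* Let $\ell\ge\ell_0$. We first bound the mean, by the one-particle removal argument of [18].

Let $\psi=\psi_j$ with $j\le q$, and let $\eta=e^{-|x_1-z|/\ell}$. Write $H=H^{(N-1)}+\frac12p_1^2+U_1$, where $H^{(N-1)}$ acts on $x_2,\dots,x_N$. Test the eigenvalue equation with $\eta^2\psi$. Lemma 2 gives
$$\|p_1\eta\psi\|^2\lesssim\ell^{-2}\|\eta\psi\|^2+L^{2/3}\|S^{1/2}\eta\psi\|^2.$$
By Lemma 2 the set $\{S\le C\}$ is typical for large $C$. By (4), $S\lesssim\lambda$ therefore holds in $\psi$. So the right side is at most $L^{0.68}\|\eta\psi\|^2$, up to an error $\simeq0$.

The one-particle density matrix of $\psi$ is at most $1$. Splitting at $|p_1|=k$ and using (1), we obtain
$$N\|\eta\psi\|^2\le Ck^2\ell^2+k^{-2}N\|p_1\eta\psi\|^2.$$
The choice $k^2=L^{0.7}$ gives $m_{z,\ell}\lesssim L^{0.7}\ell^2$.

Since $|\nabla\chi|^2\lesssim\chi$, we have $|\nabla n_{z,\ell}|^2\lesssim n_{z,\ell}/\ell^2$. Lemma 1(b) and (I) give $\|(n_{z,\ell}-m_{z,\ell})P\|\lesssim L^{0.35}$. Hence $\{|n_{z,\ell}-m_{z,\ell}|\le CL^{0.35}\}$ is typical, and $n_{z,\ell}\lesssim L^{0.7}\ell^2$ on this set.

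The function $\sqrt{n_{z,\ell}}$ is $C/\ell$-Lipschitz. Within distance $\lambda$ of that set we therefore have
$$|n_{z,\ell}-m_{z,\ell}|\lesssim L^{0.35}\lambda+\lambda^2\ell^{-2}\lesssim L^{0.352}.$$

For $\ell<\ell_0$, use $n_{z,\ell}\le n_{z,\ell_0}$ and $m_{z,\ell_0}\lesssim L^{0.35}$. For the last assertion, take $\ell=1$ and let $z$ run over a grid of small fixed spacing. ∎

## 4. Removing the singularity and the tail

Let $\kappa=C_1L/b^2$, with $C_1$ a large constant, and put $d=\kappa u_b-w_{>R}$. With $\nu=\sum_i\delta_{x_i}$, define
$$D=\frac12\iint d(x-y)\,(\nu-m)(dx)\,(\nu-m)(dy),\qquad H_*(\phi)=H_a(\phi)+D.$$
By (5), $H_*$ is the sum of the kinetic energy, a one-body potential, a constant, and the pair interaction $w_{a,R}+\kappa u_b$, which has range $R$. Also
$$|\nabla^jd|\le C_j\kappa b^{-j}.\tag{7}$$

**Proposition 5.** *$H_*$ is gapped. Its ground projection $P_*$ and its curvature $\Omega_*$ satisfy $\|P_*-P\|\lesssim L^{-1/62}$ and $|\Omega_*-\Omega|\lesssim L^{-1/124}$.*

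*Proof.* **The singularity.** Fix $|\phi|\le c$ and suppress it. Put $\mathcal N_a=H_a-E_1(H_a)+1$, and let $\|\mathcal N_av\|=1$. We claim that $\mathcal T\lesssim L^{8/3}$.

Lemma 2 gives $\|Sv\|\le C$ and $\mathcal N_a\ge\frac12\sum p_i^2-CL^2$. The identity
$$\operatorname{Re}\langle Sv,\mathcal N_av\rangle=\langle S^{1/2}v,\mathcal N_aS^{1/2}v\rangle-\tfrac12\big\||\nabla S^{1/2}|v\big\|^2$$
then yields $\sum_i\|S^{1/2}p_iv\|^2\lesssim L^2$.

Next, split off particle $i$ and use
$$\operatorname{Re}\langle p_i^2v,U_iv\rangle=\langle p_iv,U_ip_iv\rangle-\tfrac12\langle v,(\Delta_iU_i)v\rangle.$$
By Lemma 2(b,c),
$$\operatorname{Re}\langle p_i^2v,\mathcal N_av\rangle\ge\tfrac12\|p_i^2v\|^2-CL^{2/3}\|S^{1/2}p_iv\|^2-\tfrac12\langle v,(\Delta_iU_i)v\rangle.$$
The left side is at most $\frac14\|p_i^2v\|^2+1$. Sum over $i$, and apply (6) and Lemma 3. For any $0<\epsilon<1$,
$$\mathcal T\lesssim L^{8/3}+\int\frac{\gamma_2(e)}{|e|^3}\,de\lesssim L^{8/3}+\epsilon\log(2/\epsilon)\,\mathcal T+\epsilon^{-1}\sqrt{N\mathcal T}.$$
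Here $\mathcal T$ is finite because $H_a$ has smooth coefficients. A small fixed $\epsilon$ proves the claim.

Applying (6) and Lemma 3 once more,
$$0\le H-H_a\le Ca^3(\log L)L^{8/3}\,\mathcal N_a^2\le CL^{-1/31}\mathcal N_a^2.$$
By min–max,
$$0\le E_j(H)-E_j(H_a)\le CL^{-1/31}\big(E_j(H_a)-E_1(H_a)+1\big)^2.$$
Since $H(\phi)$ is gapped, so is $H_a(\phi)$. Lemma 1(d), applied to $H_a$, gives $\|P_a(\phi)-P(\phi)\|\lesssim L^{-1/62}$.

**The tail.** In Fourier space,
$$D=\frac1{2L^2}\sum_k\hat d(k)\,|\hat\nu(k)-\hat m(k)|^2,\qquad\hat d(k)=C_1L\,\hat u(bk)-\hat w_{>R}(k).$$
For $|k|\le1/b$ we have $\hat u(bk)\ge c$ and $\hat w_{>R}(k)\le L$. So $\hat d(k)\ge0$ there if $C_1$ is large. For $|k|>1/b$ we have $\hat w_{>R}(k)\le C_nR(R|k|)^{-n}$ for all $n$. Hence $D\ge0$ up to a constant $\simeq0$. This remains true with $N-1$ particles.

For $k\ne0$, the function $\hat\nu(k)$ is $CL|k|$-Lipschitz. By Lemma 1(b) and (I), the set $\{|\hat\nu(k)-\hat m(k)|\le CL|k|\}$ is typical. For $|\phi|\le c$, (4) then gives $\|(\hat\nu(k)-\hat m(k))P_a(\phi)\|\lesssim L|k|$. Consequently
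$$P_a(\phi)DP_a(\phi)\le CL\sum_k\hat u(bk)|k|^2\lesssim L^3/b^4=L^{-0.2}.$$

By Lemma 1(d), $H_*(\phi)$ is gapped and $\|P_*(\phi)-P(\phi)\|\lesssim L^{-1/62}$ for all $|\phi|\le c$. Both projections have bounded second derivatives. Taylor's formula with step $L^{-1/124}$ gives $\|\partial_\mu P_*-\partial_\mu P\|\lesssim L^{-1/124}$ at $\phi=0$. ∎

It remains to prove that $\operatorname{dist}(2\pi\Omega_*,\mathbb Z)\simeq0$. In Sections 5–7, $E_m$ and $\psi_m$, $m\le q$, refer to $H_*$. By (4), the $\psi_m$ are concentrated. With $\mathcal N_*=H_*-E_1+1$, Lemma 2 and (6) give
$$\sum_i(1+p_i^2)\lesssim L^2\mathcal N_*,\qquad\sum_{i<j}(|x_i-x_j|+a)^{-1}\lesssim L^3\mathcal N_*.\tag{8}$$

## 5. A Hamiltonian with a light cone

A bounded operator is *supported in* $X\subset\mathbb T$ if it is the restriction to $N$ particles of a number-conserving operator acting only on the Fock space over $L^2(X)$. Operators with disjoint supports commute. Conjugation by $e^{iQ(f)}$ preserves supports.

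Put $\omega(d\ell)=1_{[a,R]}\ell^{-2}d\ell+\kappa\delta_b$. Since $u=\chi*\chi$, there is a function $\tilde V$, bounded by $L^C$, such that
$$H_*=\tfrac12d\Gamma(p^2)+Q(\tilde V)+\text{const}+\frac12\int\frac{\omega(d\ell)}{\ell^2}\int_{\mathbb T}(n_{z,\ell}-m_{z,\ell})^2\,dz.$$

Choose an even $0\le\tau\in C_c^\infty(\mathbb R)$ with $\tau(s)=s^2/2$ for $|s|\le1$. Put $\mathsf t=\Lambda^2\tau(|p|/\Lambda)$. Tile $\mathbb T$ by squares $\square$ of side between $a$ and $2a$. Since $\Lambda a=L^{0.01}$, finite propagation speed and the decay of $\hat\tau$ give $1_\square\mathsf t1_{\square'}\simeq0$ unless the squares touch. Let $\tilde{\mathsf t}\simeq\mathsf t$ be the sum of $1_\square\mathsf t1_{\square'}$ over equal or touching pairs. Define

$$\tilde H=d\Gamma(\tilde{\mathsf t})+Q(\tilde V)+\text{const}+\frac12\int\frac{\omega(d\ell)}{\ell^2}\int_{\mathbb T}\min\{(n_{z,\ell}-m_{z,\ell})^2,L^{0.72}\}\,dz.$$

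Call a vector $v$ *slow* if $\|v\|\le L^C$ and $1(|p_1|>L^\delta/a)\,v\simeq0$ for every fixed $\delta>0$.

**Lemma 6.** *Suppose $v\in\operatorname{Dom}H_*$ is concentrated and $(H_*-E_m)v$ is slow. Then $v$ and $p_1^2v$ are slow, and $\tilde Hv\simeq H_*v$.*

*Proof.* Write $H_*=H_*^{(N-1)}+\frac12p_1^2+U$, where
$$U=V(x_1)+\sum_{j\ge2}(w_a+d)(x_1-x_j)-(d*m)(x_1)+\tfrac12d(0).$$
Lemma 2(c) and the lower bound on $D$ give $H_*^{(N-1)}\ge E_m-CL^{2/3}$.

Let $U_0$ be $U$ times the indicator that every unit disc contains at most $L^{3/4}$ of the points $x_2,\dots,x_N$. By Lemma 4, $Uv\simeq U_0v$. By (6) and (7), $|\nabla_1^nU_0|\le C_nL^{7/4}a^{-n}$.

Fix $\epsilon>0$, and put $k_j=L^{j\epsilon}/a$ and $\Theta_j=1(|p_1|>k_j)$. For $j\ge1$ and every $n$, Leibniz's rule gives
$$\|\Theta_jU_0(1-\Theta_{j-1})\|\le k_j^{-2n}\|p_1^{2n}U_0(1-\Theta_{j-1})\|\le C_nL^{7/4-2n\epsilon}.\tag{9}$$

Pair $(H_*-E_m)v$ with $\Theta_jp_1^2v$. The operator $H_*^{(N-1)}$ commutes with $p_1$, and $k_j^2\ge L^{1.8}\gg L^{2/3}$. Up to errors $\simeq0$ we obtain
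$$L^{1.8}\|\Theta_jv\|\le\|\Theta_jp_1^2v\|\lesssim\|\Theta_jU_0v\|\lesssim L^{7/4}\|\Theta_{j-1}v\|.$$
Each step gains a factor $L^{-0.05}$. Taking $\epsilon=\delta/n$ and iterating $n$ times, with $n$ arbitrary, shows that $v$ and $p_1^2v$ are slow.

It follows that $d\Gamma(\tilde{\mathsf t})v\simeq\frac12d\Gamma(p^2)v$. The interaction terms agree on $v$ up to $\simeq0$ by Lemma 4. ∎

In particular the $\psi_m$ are slow, $\tilde H\psi_m\simeq E_m\psi_m$, and $[\tilde H,P_*]\simeq0$.

We use the Lieb–Robinson bound [19] in the following standard form. Suppose a time-dependent Hamiltonian is a sum of $n_0$ terms of norm at most $h$. Suppose their supports have diameter at most $s$, and each meets at most $\Delta$ of the supports. Let $O$ be supported in $X$. Then deleting all terms at distance more than $ns$ from $X$ changes the evolution of $O$ over a time $t\geq0$ by at most
$$2\|O\|\,n_0ht\,(2\Delta ht)^n/n!.\tag{10}$$
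Its proof uses only that operators with disjoint supports commute. We apply it one scale at a time in the interaction picture, as in [20].

**Lemma 7.** *Fix $j_0$. Let $L^{-1}\le s_0\le\dots\le s_{j_0}\le L$ and $1\le\mathsf v\le L$. Let*
$$\mathsf H=Q(f)+\sum_{j\le j_0}\sum_\square h_{j,\square},$$
*where $f$ is real and bounded, and for each $j$ the squares $\square$ tile $\mathbb T$ with side comparable to $s_j$. Suppose $h_{j,\square}$ is self-adjoint, is supported within $Cs_j$ of $\square$, and has norm at most $C\mathsf v/s_j$.*

*Let $O$ be supported in $X$, with $\|O\|\le L^C$. For every fixed $\delta>0$ and $|t|\le L$, $e^{it\mathsf H}Oe^{-it\mathsf H}$ is $\simeq$ an operator supported within $L^\delta(s_{j_0}+\mathsf v|t|)$ of $X$.*

*Proof.* Add the scales one at a time, starting from $Q(f)$, which preserves supports. Assume the statement, for every $\delta$, for the scales below $j$. Pass to the interaction picture with respect to those scales, for times $|t|\le s_j/\mathsf v$.

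Each evolved $h_{j,\square}$ is $\simeq$ a self-adjoint operator whose support has diameter at most $CL^\delta s_j$. By norm continuity, these approximations can be chosen piecewise constant in time. Each support meets at most $CL^{2\delta}$ others. Thus (10) with $n=\lceil L^{3\delta}\rceil$ shows that supports grow by at most $CL^{4\delta}s_j$, up to errors $\simeq0$.

For general $t$, compose $\lceil\mathsf v|t|/s_j\rceil$ such steps. Since $\delta$ is arbitrary, the induction closes. ∎

**Lemma 7 applies to $\tilde H$**, with $\mathsf v=L^{0.94}$ and $s_j=aL^{j/20}$ for $0\le j\le35$. Note that $s_{34}=b$ and $s_{35}=R$. The terms are bounded as follows.

- For fermions, $\|d\Gamma(h)\|$ is at most the trace norm of $h$. By (1), each kinetic term therefore has norm at most $\|1_\square\mathsf t^{1/2}\|_2\|\mathsf t^{1/2}1_{\square'}\|_2\lesssim\Lambda^4a^2=\mathsf v/s_0$.
- The continuous part of the interaction with $\ell\in[s_{j-1},s_j]$ and $z$ in a square of side $s_j$ has norm $\lesssim s_{j-1}^{-3}s_j^2L^{0.72}=L^{0.87}/s_j$.
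- The atom of $\omega$ at $b$ contributes $\lesssim\kappa L^{0.72}\lesssim L^{0.92}/b$ per square of side $b$.

## 6. Local generators of flux insertion

For a real vector field $\alpha$ on $\mathbb T$, put $J(\alpha)=\frac12d\Gamma(\alpha\cdot p+p\cdot\alpha)$. Let $\partial_\alpha P_*$ be the derivative of $P_*$ at $s=0$ under $p\to p-s\alpha$. It is linear in $\alpha$ and off-diagonal with respect to $P_*$. Perturbation theory and gauge covariance give
$$(\partial_\alpha P_*)\psi_m=\mathcal R_mJ(\alpha)\psi_m,\qquad\partial_{\nabla f}P_*=i[Q(f),P_*],\tag{11}$$
where $\mathcal R_m=(1-P_*)(H_*-E_m)^{-1}$.

In this section, $\alpha$ is supported in a disc of radius $Cr$, it satisfies $|\nabla^j\alpha|\le C_jL^{-1}r^{-j}$, and $J=J(\alpha)$. We need generators of small norm, so that their own flow has a light cone.

**Lemma 8.** *There is a self-adjoint $J^\flat$, supported in $\operatorname{supp}\alpha$, with $\|J^\flat\|\le C\lambda$ and $(1-P_*)J^\flat P_*\simeq(1-P_*)JP_*$.*

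*Proof.* The group $e^{isJ}$ transports each particle along the flow of $\alpha$. It preserves smooth wave functions, and bounded functions of $J$ are supported in $\operatorname{supp}\alpha$. We first show that
$$\pm(i\operatorname{ad}_J)^nH_*\le C_n\mathcal N_*\qquad(n\ge1).\tag{12}$$

For $n\ge2$, consider the three parts of $H_*=H_a+D$.

- The one-body part gives a second-order operator whose coefficients, with all their derivatives, are $O(L^{-n})$. It is controlled by (8).
- On $w_a(x-y)$ the commutator acts as $\alpha(x)\cdot\nabla_x+\alpha(y)\cdot\nabla_y$. Each derivative of $w_a$ comes with a factor $\beta(x)-\beta(y)$, where $\beta=(\alpha\cdot\nabla)^k\alpha$ has Lipschitz constant $O((Lr)^{-k-1})$. By (6), the result is $O((Lr)^{-n}(|x-y|+a)^{-1})$. It is controlled by (8), since $L^3\le(Lr)^2$.
- By (7), the term $D$ gives $O(N^2\kappa(Lb)^{-n})=O(L^3/b^4)=O(1)$.

For $n=1$, take a smooth $v\neq0$ and put $y(s)=\langle e^{-isJ}v,\mathcal N_*e^{-isJ}v\rangle>0$. The case $n=2$ gives $y''\le Cy$ on $\mathbb R$. Thus $z=y'/y$ satisfies $z'\le C-z^2$. If $|z(0)|>\sqrt C$, then $z$ would blow up in finite positive or negative time. So $|y'(0)|\le\sqrt C\,y(0)$, which completes the proof of (12).

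By (12) and the contour formula, the derivatives of $P_*(s)=e^{isJ}P_*e^{-isJ}$ satisfy $\|\partial_s^nP_*(s)\|\le C_n$. Choose a Schwartz function $\vartheta$ whose Fourier transform is supported in $(-1,1)$ and equals $1$ near $0$. Taylor's formula gives $\int\vartheta(s)P_*(s/\lambda)\,ds\simeq P_*$. Therefore, for Borel sets $I,I'$,
$$1_I(J)P_*1_{I'}(J)\simeq0\qquad\text{if }\operatorname{dist}(I,I')\ge\lambda.\tag{13}$$

Let $\Sigma$ be the spectrum of $P_*JP_*$ on $\operatorname{Ran}P_*$, and let $\Sigma_t$ be its $t$-neighbourhood. Since $\|[J,P_*]\|\le C$, we have $\|(1-1_{\Sigma_\lambda}(J))P_*\|\le C/\lambda$. So $P_*=P_*1_{\Sigma_\lambda}(J)Y$ with $\|Y\|\le2$. Now (13) gives $1_{\Sigma_{2\lambda}}(J)P_*\simeq P_*$.

Split $\Sigma_{2\lambda}$ into its intersections $I_k$ with the components of $\Sigma_{3\lambda}$. There are at most $q$ of these, of diameter at most $6q\lambda$ and at mutual distance at least $2\lambda$. By (13), $[1_{I_k}(J),P_*]\simeq0$. Choose $\mu_k\in I_k$ and set
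$$J^\flat=\sum_k(J-\mu_k)1_{I_k}(J).$$
Lemma 6 gives $\|J^2P_*\|\le L^C$. Hence $|\mu_k|\le L^C$, and Cauchy–Schwarz gives $J1_{\Sigma_{2\lambda}}(J)P_*\simeq JP_*$. The claim follows. ∎

**Proposition 9.** *There is a self-adjoint $K(\alpha)$, supported within distance $r$ of $\operatorname{supp}\alpha$, such that*
$$\|K(\alpha)\|\le C\lambda^2,\qquad i[K(\alpha),P_*]\simeq\partial_\alpha P_*.$$

*Proof.* We use the quasi-adiabatic filter of Hastings and Wen [21], with the dynamics of $\tilde H$. Let $F$ be smooth, real and odd, with $F(x)=1/x$ for $|x|\ge1$. Then $F(x)=\int\check F(t)e^{itx}dt$, with $\check F$ integrable and rapidly decreasing at infinity. Put
$$K=-i\int\check F(t/\lambda)\,e^{it\tilde H}J^\flat e^{-it\tilde H}\,dt.$$
This operator is self-adjoint and has norm at most $C\lambda^2$. Times $|t|>\lambda^2$ contribute $\simeq0$. By Lemma 7, $K$ is $\simeq$ a self-adjoint operator $K(\alpha)$ with the stated support.

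Let $v_0=(1-P_*)J\psi_m$, $v_n=\mathcal R_m^nv_0$ and $X=\tilde H-E_m$. Lemmas 6 and 8 give
$$i(1-P_*)K\psi_m\simeq\lambda F(\lambda X)v_0.$$
By (11), we must show that the right side is $\simeq v_1$.

The vector $v_0$ is concentrated, by (4) and (8). It is also slow. Indeed, for $\Theta=1(|p_1|>L^\delta/a)$ and $i\ne1$,
$$\|\Theta p_i\psi_m\|^2\le\|\Theta\psi_m\|\,\|p_i^2\psi_m\|\simeq0.$$
For the term of $J$ with $i=1$, split $\psi_m$ at $|p_1|=L^{\delta/2}/a$. The high part is negligible because $p_1^2\psi_m$ is slow, and the low part is handled as in (9). Finally, $P_*J\psi_m$ is slow because the ground states are.

By Lemma 1(c), every $v_n$ is concentrated. Lemma 6 and induction now show that every $v_n$ is slow and that $Xv_{n+1}\simeq v_n$. The function $F_0(x)=1-xF(x)$ is supported in $[-1,1]$. For every fixed $n$,
$$v_1-\lambda F(\lambda X)v_0\simeq F_0(\lambda X)v_1\simeq F_0(\lambda X)X^nv_{n+1}.$$
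The last vector has norm at most $C_n\lambda^{-n}\|v_0\|$, because $\|\mathcal R_m\|\le C$. Since $n$ is arbitrary, the left side is $\simeq0$. ∎

## 7. Proof of Theorem 1

**Lemma 10.** *Let $U_1,U_2$ be unitaries whose supports are at distance at least $cL$. If $[U_1U_2,P_*]\simeq0$, then $[U_j,P_*]\simeq0$ for $j=1,2$.*

*Likewise, let $O_1,O_2$ be self-adjoint, with such supports and with norms at most $L^C$. If $[O_1+O_2,P_*]\simeq0$, then $[O_j,P_*]\simeq0$.*

*Proof.* Put $P_j=U_jP_*U_j^*$ and $U=U_1U_2$. Suppose $\|Z\|\le L^C$ and $Z$ is $\simeq$ a sum of terms whose supports have diameter $o(L)$. Each term commutes with $U_1$ or with $U_2$, so
$$U_1^*ZU_1+U_2^*ZU_2\simeq U^*ZU+Z.$$
Taking the trace against $P_*$ gives
$$\operatorname{tr}P_1Z+\operatorname{tr}P_2Z\simeq2\operatorname{tr}P_*Z.\tag{14}$$

Let $\Pi$ project onto $|p_i|\le\Lambda$ for all $i$. First take $Z=d\Gamma(1-\zeta(|p|/\Lambda))$, where $0\le\zeta\le1$ is smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. This $Z$ has the required form, by finite propagation speed. We have $Z\ge1-\Pi$, and $\operatorname{tr}P_*Z\simeq0$ because the ground states are slow. Hence $P_j\simeq\Gamma_j:=\Pi P_j\Pi$.

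Next take $Z$ to be $H_*$ with $p^2/2$ replaced by $\mathsf t$. Its interaction has range $R=o(L)$, and $\Pi Z\Pi=\Pi H_*\Pi$. So (14) gives
$$\operatorname{tr}\Gamma_1H_*+\operatorname{tr}\Gamma_2H_*\simeq2\operatorname{tr}P_*H_*.$$
Since $\operatorname{tr}\Gamma_j\simeq q$, inequality (3) forces $\operatorname{tr}\Gamma_j(1-P_*)\simeq0$. The projections $P_j$ and $P_*$ have the same rank, so $P_j\simeq P_*$.

For the second assertion, apply the first to $e^{isO_j}$ with $s=L^{-n}$ and divide by $s$. This gives $\|[O_j,P_*]\|\le C_nL^{C-n}$ for every $n$. ∎

**Geometry.** For $\mu=1,2$ consider the strips
$$Y_\mu=\{|x_\mu|\le L/100\},\qquad Y_\mu'=\{|x_\mu-L/2|\le L/100\}.$$
Let $f_\mu$ be a fixed smooth function of $x_\mu/L$ that rises from $0$ to $1$ in the middle half of $Y_\mu$, returns to $0$ in the middle half of $Y'_\mu$, and is locally constant elsewhere. Write $\nabla f_\mu=\alpha_\mu-\alpha'_\mu$, with $\alpha_\mu$ supported in $Y_\mu$ and $\alpha'_\mu$ in $Y_\mu'$.

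Take a smooth partition of unity $(\theta_\square)$ at scale $r$, and define
$$K_\mu=\sum_\square K(\theta_\square\alpha_\mu),\qquad K'_\mu=\sum_\square K(\theta_\square\alpha'_\mu).$$
These are supported in $Y_\mu$ and $Y'_\mu$ respectively. Let $K^\circ_\mu$ be the part of the sum $K_\mu$ coming from squares centred in $\{|x|_\infty\le L/10\}$. Put
$$\bar Q_\mu=Q(f_\mu)-K_\mu+K'_\mu,\qquad Q^\circ_\mu=Q(f_\mu)-K_\mu^\circ.$$

By (11) and Proposition 9, $[\bar Q_\mu,P_*]\simeq0$. Lemma 7 applies to $\bar Q_\mu$ and $Q^\circ_\mu$, with the single scale $r$ and speed $r\lambda^2$. Over bounded times their flows enlarge supports by at most $L^{0.96}$, up to errors $\simeq0$.

**Step 1: a local formula for the curvature.** The constant vector field $e_\mu/L$ equals $\alpha_\mu+\nabla\xi_\mu$ for a bounded periodic function $\xi_\mu$. Hence $\partial_\mu P_*\simeq i[K_\mu+Q(\xi_\mu),P_*]$.

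For bounded $X,X'$ we have $\operatorname{tr}P_*[[X,P_*],[X',P_*]]=-\operatorname{tr}P_*[X,X']$. This is the trace of the Gauss–Codazzi identity used in [2]. Therefore
$$\Omega_*\simeq i\operatorname{tr}P_*[K_1+Q(\xi_1),K_2+Q(\xi_2)].$$

For any bounded $\xi$, support considerations give
$$[K_\mu,Q(\xi)]=[K_\mu,Q(\xi1_{Y_\mu})]=-[\bar Q_\mu,Q(\xi1_{Y_\mu})].$$
The trace of this against $P_*$ is $\simeq0$. Thus
$$\Omega_*\simeq i\operatorname{tr}P_*[K_1,K_2]=i\operatorname{tr}P_*[K_1^\circ,K_2^\circ].\tag{15}$$

**Step 2: one corner.** Let $\Xi=i[Q_1^\circ,Q_2^\circ]$. An operator supported in a set on which $f_\mu$ is constant commutes with $Q(f_\mu)$. Expanding the commutators therefore shows two things:

- $\Xi$ is supported in $Y_1\cap Y_2$;
- $i[\bar Q_1,\bar Q_2]-\Xi$ is supported in the other three intersections of the strips.

Lemma 10 gives $[\Xi,P_*]\simeq0$.

Moreover, $[Q_1^\circ,K_2^\circ]=[\bar Q_1,K_2^\circ]$ and $[K_1^\circ,Q_2^\circ]=[K_1^\circ,\bar Q_2]$. Both have trace $\simeq0$ against $P_*$. Expanding
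$$0=[Q(f_1),Q(f_2)]=[Q_1^\circ+K_1^\circ,\,Q_2^\circ+K_2^\circ]$$
and using (15), we obtain
$$\operatorname{tr}P_*\Xi\simeq-\Omega_*.\tag{16}$$

**Step 3: a determinant.** Define
$$\mathsf U(s)=e^{isQ_1^\circ}e^{2\pi iQ_2^\circ}e^{-isQ_1^\circ}e^{-2\pi iQ_2^\circ}.$$
Differentiation gives $\mathsf U'(s)=i\mathsf M(s)\mathsf U(s)$, where
$$\mathsf M(s)=\int_0^{2\pi}e^{isQ_1^\circ}e^{itQ_2^\circ}\,\Xi\,e^{-itQ_2^\circ}e^{-isQ_1^\circ}\,dt.$$
By Lemma 7, for $0\le s\le2\pi$ the operator $\mathsf M(s)$, and hence $\mathsf U(s)$, is $\simeq$ an operator supported within $o(L)$ of $Y_1\cap Y_2$.

The difference $\bar Q_\mu-Q^\circ_\mu$ is supported at distance at least $cL$ from that corner. By Duhamel's formula, replacing $Q^\circ_\mu$ by $\bar Q_\mu$ in the exponentials changes $\mathsf M(s)$ by $\simeq0$. With Step 2, this gives
$$[\mathsf M(s),P_*]\simeq0,\qquad\operatorname{tr}P_*\mathsf M(s)\simeq-2\pi\Omega_*.$$
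Write $\det_*$ for the determinant of the compression to $\operatorname{Ran}P_*$. Liouville's formula yields
$$\det\nolimits_*\mathsf U(2\pi)\simeq e^{-4\pi^2i\Omega_*}.\tag{17}$$

**Step 4: the determinant is $1$.** Define the flux unitaries
$$F_\mu=e^{2\pi i(Q(f_\mu1_{Y_\mu})-K_\mu)},\qquad F_\mu^\circ=e^{2\pi i(Q(f_\mu1_{Y_\mu})-K^\circ_\mu)}.$$
Both are supported in $Y_\mu$. Outside the two strips $f_\mu$ is integer valued, so
$$e^{2\pi i\bar Q_\mu}=F_\mu\,e^{2\pi i(Q(f_\mu1_{Y'_\mu})+K'_\mu)}.$$
Lemma 10 gives $[F_\mu,P_*]\simeq0$. Consequently $\det_*(F_1F_2F_1^*F_2^*)\simeq1$.

Similarly, $e^{2\pi iQ^\circ_\mu}=F^\circ_\mu e^{2\pi iQ(f_\mu1_{Y'_\mu})}$. The last factor is a multiplication operator that commutes with $F_1^\circ$ and $F_2^\circ$. Hence
$$\mathsf U(2\pi)=F_1^\circ F_2^\circ F_1^{\circ*}F_2^{\circ*}.$$

Write $F_\mu=X_\mu F^\circ_\mu$. Then $X_\mu$ is a time-ordered exponential generated by
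$$e^{itQ^\circ_\mu}(K_\mu-K^\circ_\mu)e^{-itQ^\circ_\mu},\qquad0\le t\le2\pi.$$
So $X_\mu$ is $\simeq$ an operator supported within $o(L)$ of $Y_\mu\cap\{|x|_\infty\ge L/11\}$. Up to errors $\simeq0$, $X_1$ therefore commutes with $X_2$, $F_2^\circ$ and $\mathsf U(2\pi)$. The same holds with the indices exchanged. It follows that
$$F_1F_2F_1^*F_2^*\simeq X_1X_2\,\mathsf U(2\pi)\,X_1^*X_2^*\simeq\mathsf U(2\pi).$$

By (17), $e^{-4\pi^2i\Omega_*}\simeq1$, that is, $\operatorname{dist}(2\pi\Omega_*,\mathbb Z)\simeq0$. Proposition 5 completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Put $\mathbf p=\sum_ip_i$, $U=\exp(2\pi i\sum_jx_j/L)$ and $\beta=L/\sqrt N$. Then $H(s,\phi+2\pi)=UH(s,\phi)U^*$. For every integer $k$ it follows that
$$H(s,0)-2\pi k\,\mathbf p/L+2\pi^2k^2/\beta^2\ge E_1(s).$$
Taking $k=\pm\lceil\beta\rceil$ gives
$$\pm\mathbf p/L\le C\beta^{-1}\big(H(s,0)-E_1(s)+1\big).$$

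Thus $H(s,\phi)-H(s,0)$ is a small relative form perturbation for all *complex* $|\phi|\le c\beta$. As in Lemma 1, $P(s,\phi)$ is analytic there, with
$$\|P\|+\|\partial_\phi P\|\le C,\qquad\|\partial_sP\|\le CN\|\partial_sV\|_\infty.$$

For large $\beta$ this disc contains a full period, so the gap stays open for all real $\phi$. The bundle $\operatorname{Ran}P$, glued by $U$, has Chern number
$$\mathcal C=\frac1{2\pi}\int_0^T\!\!\int_0^{2\pi}\Omega(s,\phi)\,d\phi\,ds.$$

Since $U$ does not depend on $s$ or $\phi$, the function $\Omega(s,\cdot)$ is $2\pi$-periodic. It is therefore analytic in a strip $|\operatorname{Im}\phi|\le c'\beta$, and bounded there by $CN\|\partial_sV\|_\infty$. Its $k$-th Fourier coefficient is at most this bound times $e^{-c'\beta|k|}$. Summing over $k\ne0$ and integrating over $s$ proves the estimate.

In the moving frame the ground projection is $\hat P=e^{ivs\mathbf p}Pe^{-ivs\mathbf p}$, and the spectrum is unchanged. Using $P(\partial_\phi P)P=0$, we find
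$$\hat\Omega=\Omega+i\operatorname{tr}P\big[\partial_\phi P,\,iv[\mathbf p,P]\big]=\Omega-v\,\partial_\phi\operatorname{tr}(\mathbf pP).$$
Because $U^*\mathbf pU=\mathbf p+2\pi N/L$, the quantity $\operatorname{tr}(\mathbf pP)$ increases by $2\pi qN/L$ over one period of $\phi$. Integrating over $[0,nT]\times[0,2\pi]$ gives
$$\hat{\mathcal C}=n\,\mathcal C-v\,nT\,qN/L=n\,\mathcal C-m\,qN\ell/L.\qquad∎$$
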